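\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,a4wide,hyperref}

\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\HH}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\MM}{\mathscr M}
\newcommand{\sS}{\mathscr S}
\newcommand{\sP}{\mathscr P}
\newcommand{\sU}{\mathscr U}
\newcommand{\sV}{\mathscr V}
\newcommand{\sW}{\mathscr W}
\newcommand{\sN}{\mathscr N}
\newcommand{\sB}{\mathscr B}
\newcommand{\sK}{\mathscr K}
\newcommand{\sE}{\mathscr E}
\newcommand{\sO}{\mathscr O}
\newcommand{\vare}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
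\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Structure theory beyond codimension one]{Structure Theory of Collapsed Spaces with Lower Ricci Curvature Bounds beyond Codimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\RCD(K,N)$-space, collapsed or not, is a \emph{rectifiable space with rectifiable boundary} outside a set whose codimension with respect to the reference measure is at least $1+\sigma(N)>1$. Off this set the tangent cone is unique as a metric space, and is either $\R^k$ or the half-space $\R^k_+$, where $k$ is the essential dimension. The proof rests on a rigidity theorem and a Carleson estimate for the Laplacian of Busemann functions, together with an estimate for the heat kernel on the diagonal which prevents tangent cones from losing dimension at too many scales. The result is new also for limits of Riemannian manifolds.
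\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Spaces with Ricci curvature bounded from below are by now well understood \emph{up to a set of measure zero}. For limits of Riemannian manifolds this is the work of Cheeger-Colding \cite{CC97,CC00a,CC00b} and Colding-Naber \cite{CN12}. For a general $\RCD(K,N)$-space $(X,\sfd,\mm)$, Mondino-Naber \cite{MN} proved rectifiability and the $\mm$-a.e. uniqueness of tangent cones. Bru\`e-Semola \cite{BS20} then showed that the dimension of these cones is $\mm$-a.e. equal to one integer $k\le N$, the \emph{essential dimension} of $X$.

In the noncollapsed case $\mm=\HH^N$ one can see much further. Outside a set of codimension two each tangent cone is a euclidean space or a half-space \cite{CC97,DPG}, and Bru\`e-Naber-Semola \cite{BNS} proved that the half-space points form a rectifiable boundary. These results start from the sharp monotonicity of volume ratios, which makes every tangent cone a metric cone and propagates flatness to all smaller scales.

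Both consequences of monotonicity fail under collapse. Tangent cones need not be metric cones, and their dimension may change with the scale \cite{CC97}. Pan-Wei \cite{PW} constructed a limit space, homeomorphic to a half-plane, whose edge has larger Hausdorff dimension than its interior and has no tangent cone containing a line. Hupp-Naber-Wang \cite{HNW} constructed limit spaces with no manifold point. Thus the size of the singular set has to be measured with $\mm$, and in this sense Cheeger and Colding expected its codimension to be at least one \cite[p.~408]{CC97}. Three results go beyond the almost everywhere theory in this direction. Bru\`e-Pasqualetto-Semola \cite{BPSa,BPSb} obtained euclidean tangent cones almost everywhere for perimeter measures; these measures do not see the boundary of the space or purely unrectifiable sets. Ren \cite{Ren} proved that all regular points of a Ricci limit space have dimension $k$. Bru\`e-Deng \cite{BD} proved that $X$ is a surface, possibly with boundary, when $k=2$.

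The purpose of this paper is to determine the structure of an arbitrary $\RCD(K,N)$-space in codimension one, and a definite amount beyond it. Following \cite{CC00a}, for $c\ge0$ we consider the outer measure of codimension $c$,
\[
\HH^{-c}_\rho(F):=\inf\Big\{\sum_a \frac{\mm(B_{r_a}(x_a))}{r_a^{c}}\,:\,F\subset\bigcup_aB_{r_a}(x_a),\ r_a\le\rho\Big\},\qquad
\HH^{-c}:=\lim_{\rho\downarrow0}\HH^{-c}_\rho .
\]
On $\R^k$ this is comparable to $\HH^{k-c}$. Let $\Reg$ be the set of points at which every tangent cone is $\R^k$. Let $\partial^*X$ be the set of points at which every tangent cone is isometric to $\R^k_+=\R^{k-1}\times[0,\infty)$, pointed at the origin. Our main result is the following.

\begin{theorem}[Rectifiability with boundary]\label{thm:main}
For every $N\in(1,\infty)$ there is $\sigma=\sigma(N)>0$ with the following property. Let $(X,\sfd,\mm)$ be an $\RCD(K,N)$-space of essential dimension $k$. Then there is a set $\Sigma$ such that
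\[
X=\Reg\cup\partial^*X\cup\Sigma,\qquad \HH^{-1-\sigma}(\Sigma)=0,
\]
and, for every $\vare>0$,
\begin{enumerate}
\item $\Reg\setminus\Sigma$ is covered by countably many closed sets, each $(1+\vare)$-biLipschitz to a subset of $\R^k$;
\item $\partial^*X\setminus\Sigma$ is covered by countably many closed sets, each $(1+\vare)$-biLipschitz to a subset of $\R^{k-1}$.
\end{enumerate}
\end{theorem}

So the only singularity of codimension less than $1+\sigma$ is an ordinary rectifiable boundary. Snowflaked edges, horns, cone points and nonunique tangent cones all lie in $\Sigma$. The Sobolev $p$-capacity of $B_r(x)$ is at most $C\mm(B_r(x))r^{-p}$ for $r\le1$, so we obtain at once:

\begin{corollary}[Quasi-everywhere uniqueness of tangent cones]
Let $1\le p\le1+\sigma(N)$. Outside a set of zero $p$-capacity the tangent cone of $X$ is unique as a pointed metric space, and is either $\R^k$ or $\R^k_+$.
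\end{corollary}

\begin{remark}
We do not obtain the optimal exponent. The product of $\R^{k-2}$ with a two dimensional cone shows that $\sigma<1$. We expect every $\sigma<1$ to be admissible, but we prove this only for the part of $\Sigma$ inside $\Reg\cup\partial^*X$; our value of $\sigma$ comes from compactness arguments. Note also that the measure on a tangent half-space need not be Lebesgue: the boundary of $(\R^k_+,x_k^\alpha\,\d x)$ has codimension $1+\alpha$, with $\alpha>0$ arbitrarily small.
\end{remark}

\subsection{Outline of Paper and Proof}
We stratify $X$ by the rank of harmonic maps. For $u=(u^1,\dots,u^j)$ let $\Gamma(u)$ be the matrix with entries $\la\nabla u^a,\nabla u^b\ra$. Put $A_0:=X$ and
\[
A_j:=\Big\{x\in X:\ \lim_{r\downarrow0}\fint_{B_r(x)}|\Gamma(u)-I|\,\d\mm=0\ \text{ for some harmonic map $u$ from a neighborhood of $x$ to $\R^j$}\Big\}.
\]
Theorem \ref{thm:main} follows from the next statement, with $\Sigma:=(\Reg\setminus A_k)\cup(X\setminus A_{k-1})$.

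\begin{theorem}\label{thm:strata}
Let $(X,\sfd,\mm)$ be an $\RCD(K,N)$-space of essential dimension $k$.
\begin{enumerate}
\item $A_k\subset\Reg$ and $A_{k-1}\subset\Reg\cup\partial^*X$. The sets $A_k$ and $A_{k-1}\cap\partial^*X$ have coverings as in (1) and (2) of Theorem \ref{thm:main}, respectively.
\item $\HH^{-c}(\Reg\setminus A_k)=\HH^{-c}(\partial^*X\setminus A_{k-1})=0$ for every $c<2$.
\item $\HH^{-1-\sigma}(A_j\setminus A_{j+1})=0$ for $0\le j\le k-2$, where $\sigma=\sigma(N)>0$.
\end{enumerate}
\end{theorem}

The main point is (3). At a point of $A_j\setminus A_{j+1}$ each tangent cone is a product $\R^j\times Z$, and we sort the scales into three kinds.

The first kind consists of the scales at which $Z$ almost splits. There a maximal function argument for the Hessian of splitting maps, as in \cite{CC00b,BPSa}, shows that $X\setminus A_{j+1}$ is small in every codimension less than two. This is recalled in Section \ref{sec:charts}.

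The second kind consists of the scales at which $Z$ is almost a half-line with Lebesgue measure. These give no gain over codimension one. In Section \ref{sec:heat} we show that, when $j+1<k$, a definite proportion of the scales at \emph{every} point are not of this kind. The tool is a bound for the derivative of $\log p_s(y,y)$ along gradient fields, uniform in $s$. It is a relative of the Green function estimates of Bru\`e-Semola \cite{BS20}, and of Ren's \cite{Ren} estimates for a regularized logarithmic density.

The remaining scales are treated in Section \ref{sec:horo}, which is the core of the paper. If $\beta$ is a Busemann function on $Z$, then $\mu=-\Delta\beta$ is a locally finite measure with definite codimension one density wherever $Z$ does not split. We prove that, unless $Z$ splits or is a half-line with Lebesgue measure, part of $\mu$ must lie at points which split at all smaller scales. Each such scale therefore uses up a new portion of $\mu$, which gives a Carleson estimate. The use of Laplacians of distance functions to detect the boundary goes back to \cite{BNS} in the noncollapsed case.

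In Section \ref{sec:proof} we turn the Carleson estimate into a power gain by counting patterns of scales, in the spirit of quantitative stratification \cite{ChN} and mean porosity \cite{KR}. The Appendix shows that the charts of $\Reg$ are onto up to sets which are small in every codimension less than two.

\section{Preliminaries and notation}

\subsection{Spaces and rescalings}
All spaces have full support, and $X$ has more than one point. The facts quoted below hold equally for the reduced condition $\RCD^*(K,N)$ used in \cite{MN}. After rescaling and enlarging $N$ we may assume $K\in[-1,0]$ and $N\ge2$. We write $V(x,r):=\mm(B_r(x))$. Unless stated otherwise, $C$ depends only on $N$ and on the exponent $c$ in use.

Let $\MM$ be the compact space of normalized pointed $\RCD(-1,N)$-spaces, with a distance $\mathsf D$ inducing pointed measured Gromov-Hausdorff convergence. For $r\le1$ let $X_{x,r}\in\MM$ be the normalization of $(X,r^{-1}\sfd,\mm,x)$; when $K=0$ we allow all $r>0$. We call $X_{x,2^{-i}}$ the \emph{level $i$} of $x$. For $(Y,y)\in\MM$ we put $2Y:=Y_{y,1/2}$. Finally,
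\[
\sS_j:=\{Y\in\MM:\ Y\text{ is }\RCD(0,N)\text{ and }Y=\R^j\times Z\},\qquad
\sP_j:=\{\R^j\times Z\in\sS_j:\ Z\text{ is unbounded}\}.
\]
Both sets are compact. By the splitting theorem \cite{G13}, $\sS_1$ consists of the $\RCD(0,N)$-spaces containing a line, and the factor $Z$ is again $\RCD(0,N)$ or a point. We will use:

\smallskip
(P1) The essential dimension is lower semicontinuous on $\MM$ \cite{Kit}. A space of essential dimension one is isometric to a line, a half-line, a segment or a circle \cite{KL}.

\subsection{Calculus and heat kernel}
We use freely the Bishop-Gromov and Poincar\'e inequalities \cite{Raj}, the Laplacian comparison \cite{G15}, the cut-off functions with bounded Laplacian of \cite[Lemma 3.1]{MN}, the Cheng-Yau estimate for harmonic functions \cite{J}, and the a.e. equality of $|\nabla f|$ with the local Lipschitz constant \cite{Ch}. We also need the following.

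\smallskip
(P2) \cite{G18} Each $f\in D(\Delta)$ has a Hessian, with $\|\Hess f\|_2^2\le\|\Delta f\|_2^2+|K|\,\|\nabla f\|_2^2$. For Lipschitz $f,g\in D(\Delta)$ the product rule $\nabla\la\nabla f,\nabla g\ra=\Hess f(\nabla g)+\Hess g(\nabla f)$ holds. If $u$ is harmonic on $B_{3r}(x)$ with $r\le 1$, Bochner's inequality gives
\[
r^2\fint_{B_{2r}(x)}|\Hess u|^2\,\d\mm\le C\fint_{B_{3r}(x)}\Big(\big||\nabla u|^2-1\big|+r^2|K||\nabla u|^2\Big)\d\mm .
\]

(P3) \cite{GT} Let $f\in D(\Delta)$, and let $(\mu_t)$ be a $W_2$-geodesic with bounded supports and uniformly bounded densities. Then $\frac{\d^2}{\d t^2}\int f\,\d\mu_t=\int\Hess f(\nabla\varphi_t,\nabla\varphi_t)\,\d\mu_t$, where the $\varphi_t$ are Kantorovich potentials. For fixed $y$, almost every $z$ is joined to $y$ by a unique geodesic $\gamma^z:[0,1]\to X$ with $\gamma^z_0=y$ \cite{GRS}. If $F$ is bounded, the images of $\mm|_F$ under $z\mapsto\gamma^z_t$ have uniformly bounded densities for $t\in[\vare,1]$.

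\smallskip
(P4) \cite{JLZ,St} The heat kernel $p^y_t(z)=p_t(y,z)$ of the semigroup $P_t$ satisfies, for bounded $t$,
\[
p^y_t(z)\ge\frac{e^{-C\sfd^2(y,z)/t}}{CV(y,\sqrt t)},\qquad
\big(p^y_t+\sqrt t\,|\nabla p^y_t|+t|\Delta p^y_t|\big)(z)\le\frac{Ce^{-\sfd^2(y,z)/Ct}}{V(y,\sqrt t)} .
\]

(P5) \cite{AH17,AH18,AHT} Let $(X_i,x_i)\to(Y,y)$ in $\MM$. A harmonic function on a ball of $Y$ is, on each smaller ball, a uniform and strong $W^{1,2}$ limit of harmonic functions on $X_i$. The kernels $p_1^{x_i}$ converge locally uniformly to $p^y_1$, and their Laplacians converge strongly in $L^2$. If equi-Lipschitz superharmonic functions converge locally uniformly, their Laplacians converge weakly as measures.

\subsection{Splitting maps}
A harmonic map $u:B_r(x)\to\R^j$ is \emph{$(j,\vare)$-splitting} if $|\nabla u^a|\le C_N$, for a fixed large constant $C_N$, and
\[
\fint_{B_r(x)}\big(|\Gamma(u)-I|+r^2|\Hess u|^2\big)\,\d\mm\le\vare .
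\]
The functional form of the almost splitting theorem reads as follows \cite{ABS,BPS21,BPSa}.

\smallskip
(P6) For each $\vare>0$ there are $r_0>0$ and a neighborhood of $\sS_j$ in $\MM$ such that, if $X_{x,r}$ lies in this neighborhood and $r\le r_0$, then $B_{2r}(x)$ carries a $(j,\vare)$-splitting map. No restriction on $r$ is needed if $K=0$.

\smallskip
(P7) Let $(X_i,x_i)\to Y$ be $\RCD(K_i,N)$-spaces with $K_i\to0$. Let $u_i:B_{R_i}(x_i)\to\R^j$ be harmonic and equi-Lipschitz, with $R_i\to\infty$ and $u_i(x_i)=0$. Suppose that $\int_{B_R(x_i)}|\Gamma(u_i)-I|\to0$ for each $R$. Then $Y=\R^j\times Z$, and a subsequence of the $u_i$ converges to the projection onto $\R^j$.

\section{Persistence of splitting maps in codimension less than two}\label{sec:charts}

Fix $c\in(1,2)$. For a $(j,\vare)$-splitting map $u$ on $B_{2r}(x)$ define the good set
\[
G(u):=\Big\{y\in B_r(x):\ s^2\fint_{B_s(y)}|\Hess u|^2\,\d\mm\le\tau^2(s/r)^{2-c}\ \text{ for all }s\le r\Big\}.
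\]

\begin{lemma}\label{lem:good}
If $\tau=\tau(N,c)$ is small and $\vare\le\tau$, the following hold.
\begin{enumerate}
\item For each $y\in G(u)$ there is a symmetric matrix $\Gamma_y$ with $|\Gamma_y-I|\le1/2$ and
\[
\fint_{B_s(y)}|\Gamma(u)-\Gamma_y|\,\d\mm\le C\tau(s/r)^{1-c/2}\qquad\text{for all }s\le r.
\]
In particular $G(u)\subset A_j$.
\item Every $F\subset B_r(x)\setminus G(u)$ is covered by balls $B_{r_a}(y_a)$, with $y_a\in F$ and $r_a$ a power of $2$, such that
\[
r_a\le C\vare^{1/N}r,\qquad\sum_aV(y_a,r_a)\,r_a^{-c}\le C\vare\,V(x,r)\,r^{-c}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\nabla\Gamma(u)|\le C|\Hess u|$, the Poincar\'e inequality bounds the mean oscillation of $\Gamma(u)$ on $B_s(y)$ by $C\tau(s/r)^{1-c/2}$. Summing over dyadic scales gives (1). The map $\Gamma_y^{-1/2}u$ shows that $y\in A_j$.

For each $y\in F$ there is $s\le r$ with $V(y,s)s^{-c}\le\tau^{-2}r^{2-c}\int_{B_s(y)}|\Hess u|^2$. The Vitali covering lemma gives the second estimate in (2). The first follows from it, because $V(y_a,r_a)\ge C^{-1}(r_a/r)^NV(x,r)$.
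\end{proof}

\begin{lemma}[Runs of splitting levels]\label{lem:run}
There are $n_0$ and a neighborhood $\sU$ of $\sS_j$, depending only on $N$ and $c$, with the following property. Let $n_0\le i\le i'$ and $F\subset B_{2^{-i}}(x)\setminus A_j$. Suppose that the levels $i+1,\dots,i'$ of each point of $F$ lie in $\sU$. Then
\[
\HH^{-c}_{2^{-i'}}(F)\le C\,2^{ci}\,V(x,2^{-i}).
\]
Moreover, the set of points of $X\setminus A_j$ all of whose tangent cones lie in $\sS_j$ is $\HH^{-c}$-negligible.
\end{lemma}

\begin{proof}
By (P6) and Lemma \ref{lem:good} we can choose $\sU$ and $n_0$ so that the following replacement is possible. If $X_{y,r}\in\sU$ and $r\le2^{-n_0}$, then $F\cap B_r(y)$ is covered by balls centered in $F$, with dyadic radii at most $r/2$, and with $\sum V(y_a,r_a)r_a^{-c}\le\frac12V(y,r)r^{-c}$.

Cover $F$ by boundedly many balls of radius $2^{-i-1}$ centered in $F$. Replace every ball of radius larger than $2^{-i'}$, and repeat. After finitely many rounds we obtain the first claim. If all levels after $i$ lie in $\sU$, we can replace every ball in every round, and each round halves the sum. The set in the last claim is a countable union of sets $F$ of this kind.
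\end{proof}

\section{The heat kernel on the diagonal and the dimension of tangent cones}\label{sec:heat}

For $2\le k\le N$ let $\sE_k\subset\MM$ be the compact set of euclidean spaces and half-spaces of dimensions $1,\dots,k-1$, with Lebesgue measure and arbitrary base point. In this section we prove the following.

\begin{theorem}\label{thm:noncollapse}
There are $\kappa=\kappa(N)>0$ and an open set $\sV=\sV(N,k)\supset\sE_k$ such that, at every point $x$ of every $\RCD(-1,N)$-space of essential dimension $k$,
\[
\liminf_{n\to\infty}\frac1n\,\#\{i\le n:\ X_{x,2^{-i}}\notin\sV\}>\kappa .
\]
\end{theorem}

For $s\le1$ put $v_s(y):=-\log p_s(y,y)$. By (P4) the function $v_s$ is $C/\sqrt s$-Lipschitz, and $|v_s-\log V(\cdot,\sqrt s)|\le C$. Along gradient fields there is a bound which does not degenerate as $s\downarrow0$.

\begin{lemma}\label{lem:diag}
Let $f\in D(\Delta)$ be Lipschitz, and put $h:=|\Hess f|+|\Delta f|$. Then
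\begin{equation}\label{eq:diag}
|\la\nabla f,\nabla v_s\ra|\le C\int_0^{Cs}P_th\,\frac{\d t}{\sqrt{st}}\qquad\mm\text{-a.e.}
\end{equation}
In particular $\|\la\nabla f,\nabla v_s\ra\|_q\le C\|h\|_q$ for $q=1,2$.
\end{lemma}

\begin{proof}
Put $g(y):=p_s(y,y)=\int(p^y_{s/2})^2\,\d\mm$. For $0<t\le s/2$ let $\phi:=p^y_{s-t}$, $\psi:=p^y_t$ and
\[
\Phi_y(t):=\int\la\nabla f,\nabla\phi\ra\,\psi\,\d\mm .
\]
Integrating by parts and using the product rule in (P2), we find
\begin{align*}
\Phi_y'(t)&=\int\big(\psi\,\Delta\phi\,\Delta f+\la\nabla f,\nabla\psi\ra\Delta\phi+\la\nabla f,\nabla\phi\ra\Delta\psi\big)\,\d\mm\\
&=\int\Big(\Delta f\,\big(\psi\Delta\phi+\la\nabla\phi,\nabla\psi\ra\big)-2\Hess f(\nabla\phi,\nabla\psi)\Big)\,\d\mm .
\end{align*}
By (P4) we have $\phi+\sqrt s|\nabla\phi|+s|\Delta\phi|\le Cg(y)$ and $\psi+\sqrt t|\nabla\psi|\le Cp^y_{Ct}$. Therefore
\[
|\Phi'_y(t)|\le\frac{Cg(y)}{\sqrt{st}}P_{Ct}h(y),\qquad
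|\Phi_y(s/2)|=\frac12\Big|\int\Delta f\,(p^y_{s/2})^2\,\d\mm\Big|\le Cg(y)P_{s/2}h(y).
\]
Again by (P4), $P_{s/2}h$ is bounded by the right hand side of \eqref{eq:diag}. Hence so is $|\Phi_y(t)|/g(y)$, for every $t$.

It remains to let $t\downarrow0$. By the semigroup property,
\[
\Phi_y(t)=\int p_{s/2-t}(y,z)\;P_t\la\nabla f,\nabla p^z_{s/2}\ra(y)\,\d\mm(z).
\]
The strong continuity of $P_t$ in $L^1$ and the Gaussian bounds show that, as a function of $y$, this converges in $L^1_{loc}$ to
\[
\int p_{s/2}(y,z)\la\nabla f,\nabla p^z_{s/2}\ra(y)\,\d\mm(z)=\tfrac12\la\nabla f,\nabla g\ra(y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:drift}
Fix $x\in X$ and put $\alpha(t):=P_tv_s(x)$.
\begin{enumerate}
\item $t|\alpha'(t)|\le C$ for $s\le t\le1$.
\item There are $\eta>0$ and a neighborhood of $\sE_k$, depending only on $N$, such that $t|\alpha'(t)|\le1/8$ whenever $X_{x,\sqrt t}$ lies in this neighborhood, $t\le\eta$ and $s\le\eta t$.
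\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $t=1$ and normalize the measure; this changes $v_s$ by a constant. With $p:=p^x_1$ we have $\alpha'(1)=-\int\la\nabla p,\nabla v_s\ra\,\d\mm$. Apply (P2) to the product of $p$ with a cut-off function of $B_1(z)$. By (P4), the $L^2$ norm of $|\Hess p|+|\Delta p|$ on $B_1(z)$ is at most $Ce^{-\sfd^2(x,z)/C}$. By Lemma \ref{lem:diag}, the function $\la\nabla p,\nabla v_s\ra$ is then bounded in $L^1\cap L^2$, and its $L^1$ norm outside $B_R(x)$ tends to zero uniformly as $R\to\infty$. This proves (1).

For (2), consider $\RCD(K_i,N)$-spaces $X_i\to H\in\sE_k$ with $K_i\to0$, and times $s_i\to0$. Denote the corresponding functions by $p_i$ and $v_i$. We must show that $\la\nabla p_i,\nabla v_i\ra\to0$ in $L^1$. The boundary of $H$ is negligible, so by the bounds above it is enough to prove this on balls $B_\rho(z_i)$, where $z_i\to z$ and $B_{10\rho}(z)$ lies in the interior of $H$.

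By (P5) there are harmonic maps $u_i$ on $B_{8\rho}(z_i)$ converging to the euclidean coordinates. Then $\Gamma(u_i)\to I$ and, by (P2), $\Hess u_i\to0$ in $L^2(B_{4\rho}(z_i))$. Let $\chi_i$ be cut-off functions with bounded Laplacian, equal to $1$ on $B_{2\rho}(z_i)$ and supported in $B_{4\rho}(z_i)$. Apply \eqref{eq:diag} to $f=\chi_iu^a_i$. On $B_{2\rho}(z_i)$ the function $h$ tends to zero in $L^1$. Elsewhere it is bounded in $L^1$, and its contribution on $B_\rho(z_i)$ vanishes because $s_i\to0$. Hence
\begin{equation}\label{eq:coord}
\la\nabla u^a_i,\nabla v_i\ra\to0\quad\text{in }L^1(B_\rho(z_i)).
\end{equation}

The limit $\bar p$ of the $p_i$ is a heat kernel of $H$, and is therefore smooth. Put $w_i:=p_i-\bar p(u_i)$. By (P5) and the chain rule, $w_i\to0$ and $\Delta w_i\to0$ in $L^2(B_{6\rho}(z_i))$. The Caccioppoli inequality and (P2) show that the Hessian and the Laplacian of $\chi_iw_i$ tend to zero in $L^2$. So $\la\nabla w_i,\nabla v_i\ra\to0$ in $L^2(B_\rho(z_i))$, by Lemma \ref{lem:diag}. Since $\nabla p_i=\nabla w_i+\sum_a\partial_a\bar p(u_i)\nabla u_i^a$, the claim follows from \eqref{eq:coord}.
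\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncollapse}]
The set $\sE_k$ is compact and invariant under dilations, and its elements are convex sets of dimension at most $k-1$. We can therefore choose $\sV$ so small that $X_{x,r}\in\sV$ has two consequences: $X_{x,r'}$ lies in the neighborhood of Lemma \ref{lem:drift} for all $r'\in[r/2,r]$, and $V(x,r/2)\ge2^{-k+3/4}V(x,r)$.

Let $n'$ be the number of levels $i\le n$ of $x$ outside $\sV$. The second consequence and doubling give
\begin{equation}\label{eq:lower}
\log_2V(x,2^{-n})\ge-(k-\tfrac34)n-Cn'-o(n).
\end{equation}
Now take $s=4^{-n}$. Since $v_s$ is $C/\sqrt s$-Lipschitz, $\alpha(s)=\log V(x,2^{-n})+O(1)$. At $\mm$-a.e. $y$ the tangent cone is $\R^k$, so $v_s(y)/\log s\to k/2$. By Bishop-Gromov these quotients are dominated by a function of linear growth. Thus $\alpha(1)=-kn\log2+o(n)$.

By Lemma \ref{lem:drift}, the variation of $\alpha$ on $[4^{-i-1},4^{-i}]$ is at most $C$ for $i<n$. If the level $i$ lies in $\sV$ it is at most $\frac14\log2$, apart from boundedly many $i$. Hence
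\[
\log_2V(x,2^{-n})\le-(k-\tfrac14)n+Cn'+o(n).
\]
Together with \eqref{eq:lower} this gives $n'\ge n/C-o(n)$.
\end{proof}

\section{Rigidity and a Carleson estimate via Busemann functions}\label{sec:horo}

In this section $Z$ is an unbounded $\RCD(0,N)$-space, and Lemma \ref{lem:good} is used with $c=3/2$. By a \emph{horofunction} we mean a $1$-Lipschitz function $\beta:Z\to\R$ such that every point is the origin of a ray along which $\beta$ decreases with unit speed. Busemann functions of rays are examples, and the class is closed under rescaling and under limits in $\MM$.

A horofunction has $|\nabla\beta|=1$ a.e. On $\{\beta>-t\}$ it equals $\sfd(\cdot,\{\beta\le-t\})-t$. Letting $t\to\infty$ in the Laplacian comparison, we see that
\[
\mu:=-\Delta\beta
\]
is a nonnegative measure. Testing with a Lipschitz cut-off function gives
\begin{equation}\label{eq:theta}
\Theta(x,r):=\frac{r\,\mu(B_r(x))}{V(x,r)}\le C .
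\end{equation}
By (P5) the measure $\mu$ passes weakly to limits. If $\mu=0$, then by (P7) the space $Z$ splits and $\beta$ is the euclidean coordinate.

\subsection{Leaking balls}
We first produce splitting functions with an almost linear estimate in $\Theta$. The truncation argument is that of \cite{BG}.

\begin{lemma}\label{lem:replace}
If $0<\Theta:=\Theta(x,4r)\le1/2$, then $B_{2r}(x)$ carries a $(1,C\Theta\log(1/\Theta))$-splitting function.
\end{lemma}

\begin{proof}
Assume $r=1$ and $V(x,4)=1$. Let $u$ be harmonic on $B_4(x)$ with $v:=\beta-u\in W^{1,2}_0(B_4(x))$. By comparison $0\le v\le8$, so $|\nabla u|\le C$ on $B_3(x)$. Testing $-\Delta v=\mu$ with $\min(v,t)$ gives
\[
\int_{\{v<t\}}|\nabla v|^2\,\d\mm\le t\Theta .
\]
As $Z$ is unbounded, the Poincar\'e inequality holds on $W^{1,2}_0(B_4(x))$ with a uniform constant. It gives $\mm(\{v\ge t\})\le C\Theta/t$. By Cauchy-Schwarz, the integral of $|\nabla v|$ is at most $C\Theta$ on $\{v<\Theta\}$ and on each set $\{t\le v<2t\}$. Summing over dyadic $t\in[\Theta,8]$,
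\[
\int_{B_3(x)}\big||\nabla u|^2-1\big|\,\d\mm\le C\int|\nabla v|\,\d\mm\le C\Theta\log(1/\Theta).
\]
The Hessian bound follows from (P2).
\end{proof}

Let $\gamma:=1/(4N)$. If $u$ is $(1,\vare)$-splitting on $B_{2r}(x)$ with $\vare\le\tau$, then \eqref{eq:theta} and Lemma \ref{lem:good}(2) give
\begin{equation}\label{eq:superlinear}
\mu(B_r(x)\setminus G(u))\le C\sum_a\frac{V(y_a,r_a)}{r_a}\le C\vare^{1+2\gamma}\,\frac{V(x,r)}r .
\end{equation}
We now fix $\Theta_0,\Theta_1\in(0,1/2)$ and an open neighborhood $\sO$ of $\sS_1$, in this order and depending only on $N$. We say that the ball $B_r(x)$ is \emph{leaking} if one of the following holds:
\begin{enumerate}
\item[(L1)] $\Theta(x,4r)<\Theta_0$ and $\Theta(x,r)>\Theta(x,4r)^{1+\gamma}$;
\item[(L2)] $\Theta(x,r)>\Theta_1$ and $Z_{x,r}\in\sO$.
\end{enumerate}
The choices are made so that
\begin{equation}\label{eq:leak}
\text{a leaking ball has a splitting function $u$ on $B_{2r}(x)$ with }\ \mu(G(u))\ge\tfrac12\mu(B_r(x)),
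\end{equation}
where $u$ satisfies the hypothesis of Lemma \ref{lem:good}, and so that
\begin{equation}\label{eq:theta1}
\Theta(x,r)\le\Theta_1\quad\Longrightarrow\quad\Theta(y,r/2)<\Theta_0\ \text{ for all }y\in B_{r/2}(x).
\end{equation}
Indeed, in case (L1) property \eqref{eq:leak} follows from Lemma \ref{lem:replace} and \eqref{eq:superlinear} if $\Theta_0$ is small. Doubling then gives \eqref{eq:theta1} for small $\Theta_1$. In case (L2) property \eqref{eq:leak} follows from (P6) and \eqref{eq:superlinear} if $\sO$ is small.

\subsection{The rigidity theorem}

\begin{theorem}\label{thm:rigid}
Suppose that some horofunction on $Z$ has no leaking ball. Then either $Z$ contains a line, or $Z$ is a half-line with a multiple of Lebesgue measure.
\end{theorem}

\begin{proof}
We may assume that $S:=\supp\mu$ is nonempty, since otherwise $Z$ splits.

\medskip
CLAIM 1: \emph{$\Theta(x,r)>\Theta_1$ for all $x\in S$ and $r>0$.}

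Suppose that $\Theta(x,r)\le\Theta_1$. Since (L1) never holds, \eqref{eq:theta1} gives $\Theta(y,s_n)\le\Theta_0^{(1+\gamma)^n}$ for $y\in B_{r/2}(x)$ and $s_n:=4^{-n}r/2$. Hence $\mu(B_{s_n}(y))/V(y,s_n)\to0$ uniformly in $y$. Covering $B_{r/2}(x)$ by such balls with bounded overlap, we get $\mu(B_{r/2}(x))=0$. So $x\notin S$.

\medskip
CLAIM 2: \emph{No tangent cone at a point of $S$ contains a line. In particular $S$ contains no interior point of a geodesic and no nonconstant Lipschitz curve.}

The first assertion follows from Claim 1, since (L2) never holds. A nonconstant Lipschitz curve has a point of metric differentiability with nonzero speed \cite{Kir}, and there it blows up to a line.

\medskip
CLAIM 3: \emph{Any two points are joined by a geodesic along which $\beta$ is affine. Moreover, for each $y\in Z$,}
\begin{equation}\label{eq:affine}
\la\nabla\sfd_y^2,\nabla\beta\ra=2(\beta-\beta(y))\quad\mm\text{-a.e.},\qquad\text{where }\sfd_y:=\sfd(y,\cdot).
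\end{equation}

On $Z\setminus S$ the function $\beta$ is harmonic with $|\nabla\beta|=1$, so $\Hess\beta=0$ there by (P2). Let $B$ be a ball whose triple misses $S$, and let $\chi$ be a cut-off function with bounded Laplacian, equal to $1$ on $B$ and supported in its double. Fix $0<a<b<1$ and a bounded Borel set of points $z$ with $\gamma^z([a,b])\subset B$. By (P3), applied to $\chi\beta$, the integral of $\beta(\gamma^z_t)$ over this set is affine in $t\in[a,b]$.

By Claim 2, countably many choices of $B,a,b$ account for the interior of every geodesic. Hence $\beta$ is affine along $\gamma^z$ for a.e. $z$. Limits of these geodesics give the first assertion. Finally, for a.e. $z$ and all rational $\vare$,
\[
|\nabla(\sfd_y+\vare\beta)|(z)\ge1+\vare\,\frac{\beta(z)-\beta(y)}{\sfd(y,z)},
\]
because the left hand side is the local Lipschitz constant. Expanding at $\vare=0$ gives \eqref{eq:affine}.

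\medskip
CLAIM 4: \emph{$S$ is a single point $o$, and $\beta$ attains its maximum there.}

Consider the lower semicontinuous function
\[
\lambda(x):=\sup_{y\ne x}\frac{(\beta(y)-\beta(x))^+}{\sfd(x,y)}=\limsup_{y\to x}\frac{(\beta(y)-\beta(x))^+}{\sfd(x,y)},
\]
where the equality comes from Claim 3. If $x\notin S$, every blow-up of $\beta$ at $x$ has $\mu=0$ and is a euclidean coordinate, so $\lambda(x)=1$. Conversely, if $\lambda(x)=1$, then a blow-up of $\beta$ increases with unit speed along some ray from the base point. Together with a descending ray this forms a line. By Claim 2 we conclude that $S=\{\lambda<1\}$.

Suppose that $x\in S$ and $\lambda(x)>0$. We use the minimizing movement scheme \cite{AGS}. For $h>0$ put $x_0:=x$, and let $x_{i+1}$ maximize $\beta-\sfd^2(x_i,\cdot)/2h$. Write $d_i:=\sfd(x_i,x_{i+1})$. Comparing $x_{i+1}$ with nearby points gives $\lambda(x_{i+1})\le d_i/h$. Comparing it with the points of a geodesic from $x_i$, as in Claim 3, gives $\beta(x_{i+1})-\beta(x_i)\ge d_i^2/h$. Therefore
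\[
\lambda(x_{i+1})\le d_i/h\le\lambda(x_i)<1,\qquad\beta(x_{i+1})-\beta(x_i)\ge h\,\lambda(x_{i+1})^2 .
\]
So all the $x_i$ lie in $S$. Since $\lambda\ge\lambda(x)/2$ near $x$, letting $h\downarrow0$ produces a nonconstant $1$-Lipschitz curve in the closed set $S$. This contradicts Claim 2.

Thus $\lambda=0$ on $S$, so $S$ is exactly the set of maximum points of $\beta$. By Claim 3 two such points would be joined by a geodesic inside $S$, which is impossible.

\medskip
CONCLUSION. Normalize $\beta(o)=0$. For $y\in Z$ put $w_y:=\sfd_y^2-(\beta-\beta(y))^2\ge0$. By \eqref{eq:affine} we have $\la\nabla w_y,\nabla\beta\ra=0$. Suppose that $w_y(o)=0$. If $\psi\ge0$ is Lipschitz with compact support in $(0,\infty)$, then $\phi:=\psi(w_y)(\beta+R)^+$ has bounded support and vanishes at $o$. Hence
\[
0=\int\phi\,\d\mu=\int\la\nabla\phi,\nabla\beta\ra\,\d\mm=\int_{\{\beta>-R\}}\psi(w_y)\,\d\mm .
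\]
As $\psi$ and $R$ are arbitrary, $w_y\equiv0$. Taking $y=o$ gives $\beta=-\sfd_o$. Then $w_y(o)=0$ for every $y$, so $w_y\equiv0$ for every $y$. This says that $-\beta$ is an isometry onto $[0,\infty)$. Since $\beta$ is harmonic away from $o$, the measure is a multiple of Lebesgue measure.
\end{proof}

\subsection{The Carleson estimate}
Fix $j\ge0$. For $e\in[0,\infty)$ let $H_e\in\sP_j$ be the half-space $\R^{j+1}_+$ with Lebesgue measure, pointed at height $e$. Let $H_\infty:=\R^{j+1}$.

\begin{theorem}\label{thm:carleson}
Let $\sK\subset\sP_j\setminus\sS_{j+1}$ be compact and let $(Y,\bar y)\in\sP_j$. For $i\ge0$ let $Q_i\subset\bar B_2(\bar y)$ be a $2^{-i}$-separated set of points whose level $i$ lies in $\sK$, and put
\[
M_i:=2^i\sum_{y\in Q_i}V(y,2^{-i}).
\]
Then $\sup_iM_i\le C(\sK,N)$. If $\sK$ contains none of the spaces $H_e$, then $\sum_iM_i\le C(\sK,N)$.
\end{theorem}

\begin{proof}
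Let $\sK'$ be the compact set of pointed spaces $Z'$ with $\R^j\times Z'\in\sK$. None of them contains a line. Write $Y=\R^j\times Z$, fix a horofunction on $Z$, and put $\nu:=\mathcal L^j\times\mu$. By \eqref{eq:theta}, $\nu(B_R(\bar y))\le C(R,N)$.

Horofunctions on spaces $(Z',z)\in\sK'$ have nonzero Laplacian. By compactness there is $\Lambda\geq 1$ such that they all satisfy $\mu(B_\Lambda(z))\ge1/\Lambda$. After rescaling, this gives
\[
2^iV(y,2^{-i})\le C\nu\big(B_{2\Lambda2^{-i}}(y)\big)\qquad\text{for }y\in Q_i .
\]
For fixed $i$ these balls have bounded overlap, which proves the first claim.

Assume now that $\sK$ contains no $H_e$. By Theorem \ref{thm:rigid}, every horofunction on every $(Z',z)\in\sK'$ has a leaking ball. Conditions (L1) and (L2) survive a small decrease of the radius, so we may assume that the spheres of radii $r$ and $4r$ are $\mu$-negligible. They then persist along any sequence of spaces and horofunctions converging to the given one. By compactness, after enlarging $\Lambda$, there is always a leaking ball inside $B_\Lambda(z)$ whose radius and $\mu$-measure are at least $1/\Lambda$.

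Let $y=(\xi,z)\in Q_i$. Apply this to $Z_{z,2^{-i}}$, and let $G_y\subset B_{\Lambda2^{-i}}(z)$ be the good set given by \eqref{eq:leak}. Then
\[
L_y:=B_{2^{-i}}(\xi)\times G_y\qquad\text{satisfies}\qquad 2^iV(y,2^{-i})\le C\nu(L_y).
\]
It remains to show that these sets have bounded overlap, as $i$ and $y\in Q_i$ vary. There is $\theta=\theta(\sK,N)>0$ such that
\[
Z_{z',s}\notin\sK'\qquad\text{whenever }s\le\theta2^{-i}\text{ and }\sfd(z',G_y)\le\Lambda s .
\]
Otherwise Lemma \ref{lem:good}(1) and (P7) would produce a limit in $\sK'$ which splits. Consequently, if $L_y$ meets $L_{y'}$ with $y'\in Q_{i'}$ and $i'\ge i$, then $2^{-i'}>\theta2^{-i}$. So each point is covered only at boundedly many levels, and boundedly often at each of them.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The top strata}
We start with an elementary observation on tangent cones.

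\begin{lemma}\label{lem:zero-one}
Let $e$ be a continuous function from the set of tangent cones at $x$ to $[0,\infty]$ which scales like a length. Then $e\equiv0$ or $e\equiv\infty$.
\end{lemma}

\begin{proof}
Extend $e$ continuously to $\MM$, and put $e_n:=e(X_{x,2^{-n}})$. Tangent cones satisfy $e(2Y)=2e(Y)$. By compactness, for each $a\in(0,\infty)$ and all large $n$, the inequality $e_n\ge a$ implies $e_{n+1}\ge\frac32a$. Thus $\liminf e_n\ge\frac32a$ whenever $0<a<\limsup e_n$, and so $e_n\to0$ or $e_n\to\infty$. Every tangent cone is a dilation of a limit of levels.
\end{proof}

\begin{lemma}\label{lem:unbounded}
If $x\in A_j$ and $j<k$, then all tangent cones at $x$ lie in $\sP_j$.
\end{lemma}

\begin{proof}
For $j=0$ this holds because $X$ is geodesic. For $j\ge1$ each tangent cone has the form $\R^j\times Z$, by (P7). Apply Lemma \ref{lem:zero-one} to $e=\diam Z$. If $e\equiv0$, all tangent cones equal $\R^j\in\sE_k$, which contradicts Theorem \ref{thm:noncollapse}.
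\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strata}, (1) and (2)]
By (P7) and (P1) we have $A_k\subset\Reg$. At a point of $A_{k-1}$, Lemma \ref{lem:unbounded} and (P1) show that each tangent cone is isometric to $\R^k$ or to a half-space. Apply Lemma \ref{lem:zero-one} to the height of the base point, taken to be $\infty$ for $\R^k$. This gives $A_{k-1}\subset\Reg\cup\partial^*X$. Assertion (2) is the last claim of Lemma \ref{lem:run}, with $j=k$ and $j=k-1$.

We turn to the coverings. Fix a small $\vare>0$. Choose $\eta>0$ so that a pointed half-space within pointed Gromov-Hausdorff distance $\eta$ of $(\R^k_+,0)$ has its base point at height at most $\vare$. Then $\partial^*X$ is the union of the sets $D_n$ of those $y\in\partial^*X$ for which $X_{y,r}$ is $\eta$-close to $(\R^k_+,0)$ for all $r\le1/n$.

Let either $D:=A_k$ and $j:=k$, or $D:=A_{k-1}\cap D_n$ and $j:=k-1$. For $x\in D$ let $u_x$ be a map as in the definition of $A_j$. If $y\to x$ within $D$, blow up at the scale $\sfd(x,y)$. By (P7) the map $u_x$ converges to the projection onto $\R^j$. In the second case, the limits of $x$ and $y$ have heights $0$ and at most $\vare$. So all limit points of $|u_x(y)-u_x(x)|/\sfd(x,y)$ lie in $[1-\vare,1]$.

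Continuous maps on a closed ball form a separable space. By the Cheng-Yau estimate there is therefore a countable family of harmonic maps, defined on balls, such that each $u_x$ differs near $x$ from a member $u$ of the family by an $\vare$-Lipschitz map. Hence $D$ is the union of the countably many sets
\[
\Big\{x\in D:\ \big||u(y)-u(x)|-\sfd(x,y)\big|\le3\vare\,\sfd(x,y)\ \text{ for all }y\in D\cap B_{1/l}(x)\Big\}.
\]
On any subset of such a set with diameter less than $1/l$, the map $u$ is $(1+4\vare)$-biLipschitz. This property extends to the closure.
\end{proof}

\subsection{The estimate on a block of scales}
Fix $0\le j\le k-2$. Let $\kappa$ and $\sV$ be given by Theorem \ref{thm:noncollapse}. Since $j+1<k$, all the spaces $H_e$ lie in $\sV$. Let $\sU$ be an open neighborhood of $\sS_{j+1}$ for which Lemma \ref{lem:run} holds with $c=3/2$.

The arc $\{H_e\}$ meets $\sS_{j+1}$ only at $e=\infty$. Choose $e_0>0$ with $H_e\in\sU$ for $e\ge e_0$. Shrink $\sU$, keeping this property, so that its closure misses $\{H_e:e\le e_0/2\}$. Then $H_e\in\overline\sU$ implies $H_{2e}\in\sU$. Define the closed sets
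\[
\sN:=\MM\setminus\sU,\qquad\sB:=\sN\cap\big((\MM\setminus\sV)\cup2\overline\sU\big).
\]
By construction $\sN$ misses $\sS_{j+1}$, and $\sB$ contains no $H_e$. So Theorem \ref{thm:carleson} applies to $\sN\cap\sP_j$ and $\sB\cap\sP_j$, with constants depending only on $N$.

Let $\ell$ be a large integer. The first $\ell$ levels involve only boundedly many points, and $\sN$ and $\sB$ are closed. By compactness there is a neighborhood $\sW=\sW(\ell)$ of $\sP_j$ such that, for $Y\in\sW$ and in the notation of Theorem \ref{thm:carleson},
\begin{equation}\label{eq:transfer}
\max_{i\le\ell}M_i\le C\ \text{ if the levels lie in }\sN,\qquad
\sum_{i\le\ell}M_i\le C\ \text{ if the levels lie in }\sB .
\end{equation}
It is essential that $C$ does not depend on $\ell$.

For $n_1\ge n_0$ let $E$ be the set of points of $X\setminus A_{j+1}$ all of whose levels $i\ge n_1$ lie in $\sW$. By Lemma \ref{lem:unbounded}, the sets $E$ cover $A_j\setminus A_{j+1}$ as $n_1$ varies. We measure their subsets with the countably subadditive quantities
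\[
\Psi_n(F):=2^{-n/2}\,\HH^{-3/2}_{2^{-n}}(F).
\]
Thus a ball of radius $2^{-n}$ is given its codimension one weight, and smaller balls are given more.

\begin{proposition}\label{prop:block}
There is $C_0=C_0(N)\ge1$ such that, for $F\subset E$ and $n\ge n_1$, the following hold.
\begin{enumerate}
\item $\Psi_{n'}(F)\le C_0\Psi_n(F)$ whenever $n\le n'\le n+\ell$.
\item If $\ell\ge\ell(N)$, and each point of $F$ has at least $\kappa\ell/2$ of its levels $n,\dots,n+\ell-1$ outside $\sV$, then $\Psi_{n+\ell}(F)\le C_0\,\ell^{-1/2}\,\Psi_n(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a ball $B$ of radius $r$ write $|B|:=\mm(B)/r$. By doubling we may restrict to coverings with dyadic radii.

Let $B$ have radius $2^{-m}$, with $m\ge n_1$, and suppose that it meets $E$. For $m\le i\le i'\le m+\ell$, let $E_{i,i'}$ be the set of points of $E\cap B$ whose levels $i+1,\dots,i'$ lie in $\sU$ and, if $i>m$, whose level $i$ lies in $\sN$. Apply \eqref{eq:transfer} at a point of $E\cap B$. It shows that $E_{i,i'}$ is covered by balls $B'$ of radius $2^{-i}$ with $\sum|B'|\le C|B|$. Applying Lemma \ref{lem:run} in each $B'$, we get
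\begin{equation}\label{eq:runs}
\Psi_{i'}(E_{i,i'})\le C\,2^{-(i'-i)/2}\,|B| .
\end{equation}
Considering the last level in $\sN$, we see that $E\cap B=\bigcup_iE_{i,i'}$. Hence
\begin{equation}\label{eq:ball}
\Psi_{i'}(E\cap B)\le C|B|\qquad\text{for }m\le i'\le m+\ell .
\end{equation}

(1) Take a covering of $F$ admissible for $\Psi_n$. A ball $B$ of radius $2^{-m}$ contributes $2^{(m-n)/2}|B|$ to it. If $m\le n'$, then \eqref{eq:ball} gives $\Psi_{n'}(F\cap B)\le C|B|$. If $m>n'$, we keep $B$. In both cases the contribution of $B$ is multiplied by at most
\begin{equation}\label{eq:factor}
C\,2^{-(\min(m,n')-n)/2}.
\end{equation}
This proves (1).

(2) Put $n':=n+\ell$ and $l:=\lceil\sqrt\ell\,\rceil$. By \eqref{eq:factor} we only need to treat the balls with $m\le n+l$. For these it suffices to show that
\begin{equation}\label{eq:goal}
\Psi_{n'}(F\cap B)\le C\ell^{-1/2}|B| .
\end{equation}
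For large $\ell$, each point of $F\cap B$ has at least $\kappa\ell/4$ levels in $[m,n']$ outside $\sV$.

Consider first the points having more than $l$ consecutive levels of $[m,n']$ in $\sU$. Each of them lies in some $E_{i,i+l}$ with $i+l\le n'$. By \eqref{eq:runs} and part (1), their contribution to \eqref{eq:goal} is at most $C\ell\,2^{-l/2}|B|$, which is admissible.

Let $F'$ be the set of the remaining points, and suppose that $y\in F'$ has exactly $b$ levels of $[m,n']$ in $\sB$. A level outside $\sV$ lies in $\sB$ or in $\sU$. Each maximal run of levels in $\sU$ has length at most $l$, and it either ends at $n'$ or is followed by a level in $\sB$. Therefore $\kappa\ell/4\le b+(b+1)l$. So $b\ge b_0$ for an integer $b_0\ge\sqrt\ell/C$ independent of $y$.

For each $i\in[m,n']$ choose a maximal $2^{-i}$-separated set among the points of $F'$ whose level $i$ lies in $\sB$, and take the balls of radius $2^{-i}$ around these points. We obtain a finite family of balls $B'$ which covers $F'$ at least $b_0$ times. By \eqref{eq:transfer} it satisfies $\sum|B'|\le C|B|$.

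By Vitali's lemma this family has a disjoint subfamily whose triples cover $F'$. Removing it lowers the multiplicity by at most one. We can therefore extract $b_0$ such subfamilies with no ball in common, and one of them has $\sum|B'|\le C|B|/b_0$. Cover the triple of each of its balls by boundedly many balls of the original radius, and apply \eqref{eq:ball} to each. This gives $\Psi_{n'}(F')\le C|B|/b_0$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{The lower strata have codimension greater than one}

\begin{proof}[Proof of Theorem \ref{thm:strata}(3)]
Fix $\ell=\ell(N)\ge2$ so large that Proposition \ref{prop:block} holds and
\[
2C_0\,\ell^{-\kappa/4}\le\tfrac14 ,
\]
for each of the finitely many pairs $(j,k)$. Put $\sigma:=1/\ell$. It is enough to show that $\HH^{-1-\sigma}(F)=0$ for every bounded $F\subset E$.

Divide the levels $i\ge n_1$ into consecutive blocks of length $\ell$. Call a block \emph{active} for $x$ if at least $\kappa\ell/2$ of its levels lie outside $\sV$. Let $F_q$ be the set of points of $F$ for which at least $\kappa q/2$ of the first $q$ blocks are active. By Theorem \ref{thm:noncollapse}, every point of $F$ lies in $F_q$ for all large $q$.

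Split $F_q$ into at most $2^q$ sets, according to which blocks are active. To each of these sets apply Proposition \ref{prop:block} block by block, using (2) on the active blocks and (1) on the others. We obtain
\[
\Psi_{n_1+q\ell}(F_q)\le\big(2C_0\,\ell^{-\kappa/4}\big)^q\,\Psi_{n_1}(F)\le4^{-q}\,\Psi_{n_1}(F),
\]
and $\Psi_{n_1}(F)$ is finite. Put $\rho_q:=2^{-n_1-q\ell}$. Since $\sigma\le1/2$,
\[
\HH^{-1-\sigma}_{\rho_q}(F_q)\le\rho_q^{-\sigma}\,\Psi_{n_1+q\ell}(F_q)\le2^{\sigma n_1}\,2^{-q}\,\Psi_{n_1}(F).
\]
As $F\subset\bigcup_{q\ge q_0}F_q$ for every $q_0$, we conclude that $\HH^{-1-\sigma}(F)=0$. This completes the proofs of Theorems \ref{thm:strata} and \ref{thm:main}.
\end{proof}

\section*{Appendix: an $\vare$-regularity result}

By \cite{HNW}, the charts of $\Reg$ cannot in general be defined on open sets. We record that both their domains and their images fill a ball up to a set which is small in any codimension less than two. This refines the $\vare$-regularity theorem of \cite[Appendix]{MN} when $k$ is the essential dimension. The method is that of \cite{CC00b}.

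\begin{theorem}
For $c\in(1,2)$ and $\vare>0$ there is $\delta=\delta(N,c,\vare)>0$ with the following property. Let $X$ be an $\RCD(-\delta,N)$-space of essential dimension $k\ge2$, with $\mathsf D(X_{x,1},\R^k)\le\delta$. Then there are a map $u:B_1(x)\to\R^k$, a set $G\subset B_1(x)\cap A_k$ on which $u$ is $(1+\vare)$-biLipschitz, and balls $B_{r_a}(y_a)$ with $\sum_ar_a^{k-c}\le\vare$, such that
\[
B_1(x)\setminus G\subset\bigcup_aB_{r_a}(y_a),\qquad B_{1/2}(0)\setminus u(G)\subset\bigcup_aB_{r_a}(u(y_a)).
\]
\end{theorem}

\begin{proof}
Normalize $\mm$ and fix $c'\in(c,2)$. By (P5) and (P2) there is a $(k,\delta')$-splitting map $u$ on $B_5(x)$ which is uniformly $\delta'$-close to the euclidean coordinates, where $\delta'\to0$ as $\delta\to0$. For $y\in B_1(x)$ let $s_y$ be the supremum of the $s\le1$ with $s^{c'}\fint_{B_s(y)}|\Hess u|^2>\tau^2$, and let $s_y:=0$ if there is none. Put $G:=\{s_y=0\}$. By Lemma \ref{lem:good}, $G\subset A_k$.

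As in that lemma, $\fint_{B_s(y)}|\Gamma(u)-I|\le C(\tau+\delta')$ for $s_y\le s\le1$. Let $\eta>0$. By (P7), (P1) and compactness, the following holds at these scales if $\tau$ and $\delta$ are small: $X_{y,s}$ is $\eta$-close to $\R^k$, and $u$ is an $\eta s$-Gromov-Hausdorff approximation from $B_{3s}(y)$ to $B_{3s}(u(y))$. For small $\eta$ it follows that $u$ is $(1+\vare)$-biLipschitz on $G$, and that $V(y,s)\ge s^{k+c'-c}/C$ for $s_y\le s\le1$.

Choose a disjoint Vitali subfamily $B_{s_a}(y_a)$ of the balls $B_{s_y}(y)$, $y\notin G$, and put $r_a:=Cs_a$. These balls cover $B_1(x)\setminus G$, and
\[
\sum_ar_a^{k-c}\le C\sum_aV(y_a,s_a)\,s_a^{-c'}\le C\delta'/\tau^2\le\vare
\]
for small $\delta$.

Let $\xi\in B_{1/2}(0)$. Start with $s=1/100$ and a point $y\in B_{3/5}(x)$ such that $|u(y)-\xi|\le s$. As long as $s\ge s_y$, there is $y'\in B_{2s}(y)$ with $|u(y')-\xi|\le s/2$, and we replace $(y,s)$ by $(y',s/2)$. Either the process stops, or it converges to a preimage of $\xi$. In both cases we find $y\in B_1(x)$ with $|u(y)-\xi|\le s_y$. So $\xi\in u(G)$, or $\xi\in B_{r_a}(u(y_a))$ for some $a$.
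\end{proof}

\end{document}
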